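# Undecidable problems for algebraic interval exchanges.

Claude

*Autonomous unpublished manuscript*

**Abstract:** Minimality of an interval exchange can be tested when its lengths are rationally independent (Keane) or span a space of dimension two over $\mathbb Q$ (Boshernitzan). In this paper, we show that no such test exists for general algebraic lengths. We construct a single interval exchange, with lengths in a number field, whose orbits simulate a universal machine. It follows that the orbit problem and the minimality problem are undecidable for interval exchanges with algebraic lengths. In particular, reachability is undecidable for piecewise affine maps of an interval with algebraic coefficients.

*Keywords: interval exchange, ribbon graph, translation surface, minimality, undecidability. AMS codes 37E05, 37E35, 03D35.*

## 1. Introduction.

The purpose of this article is to answer the following question: given an interval exchange with algebraic lengths, can one decide whether it is minimal, or whether a given orbit passes through a given point? Any finite piece of an orbit can be computed exactly. The difficulty is to certify that a coincidence never occurs.

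An *interval exchange* is a bijection $f$ of an interval $I=[0,L)$ which is a translation on each piece of a finite partition of $I$ into half-open intervals. It is *defined over* a real number field $K$ if the lengths of the pieces belong to $K$. It is *minimal* if all its orbits are dense.

If the lengths are rationally independent, minimality can be read from the permutation (see [Kea75]). If they span a space of dimension two over $\mathbb Q$, there is an algorithm (see [Bos88], and [BC97] for quadratic fields). Under general rational relations, minimality can be unstable (see [DS17]), and to our knowledge its decidability was open.

The orbit problem has also been studied for wider classes of maps. It is undecidable for piecewise affine maps of the plane (see [Moo90], [KCG94]) and for piecewise rational maps of the line (see [KPS08]). For piecewise affine maps of the line, the question goes back to [KCG94], and algorithms are known in special cases, such as injective maps with two pieces (see [GKO23]). We prove the following.

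**Theorem 1.1.** *There are a real number field $K$ and an integer $n_0$ with the following properties.*

1. *There are an interval exchange $f:I\to I$ defined over $K$ and a point $z\in I\cap K$ such that no algorithm decides, given $x\in I\cap K$, whether $f^n(x)=z$ for some $n\geq 0$.*
2. *No algorithm decides whether an exchange of at most $n_0$ intervals, defined over $K$, is minimal.*

In the first assertion, the map and the target are fixed, and only the starting point varies. The degree of $K$ and the integer $n_0$ are large, and we do not estimate them. Irrational coefficients are essential: the theorem does not settle the reachability problem for piecewise affine maps with rational coefficients.

In Section 2, we attach an interval exchange to a weighted ribbon graph and describe its induced maps by a subtractive game. In Section 3, we construct a formal version of this game, with coefficients in $\mathbb Q(X)$, in which a fixed sequence of moves recurs after longer and longer waits. In Section 4, we realize it on a finite graph with algebraic weights. This is the phenomenon that quadratic fields exclude: the lengths are algebraic, but the induction is explicit and aperiodic. The growing waits provide unbounded memory. In Section 5, we choose the cyclic orders of the graph so that an orbit uses this memory as a queue. In the last section, we prove Theorem 1.1.

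## 2. Definitions.

### 2.1. Interval exchanges.

The *breakpoints* of an interval exchange are the left endpoints of its pieces. We will use the following classical decomposition.

**Theorem 2.1** (see [Mai43], [Bos88])**.** *Let $f:I\to I$ be an interval exchange defined over $K$. Then $I$ is a disjoint union of finitely many invariant sets, on each of which $f$ is minimal or has finite order. Each of these sets is a finite union of half-open intervals with endpoints in $K$.* □

### 2.2. Weighted ribbon graphs.

Let $G$ be a finite bipartite graph, possibly with multiple edges, with a cyclic order on the edges at each vertex. We write $e_v^+$ for the edge following $e$ at $v$. Given positive weights $x=(x_v)$ on the vertices, let
$$\Omega(x)=\{(v,e,r): e\text{ is incident to }v,\ 0<r<x_v\}.$$
We say that $(v,e,r)$ lies *in* $v$, with *offset* $r$. If $u$ is the other endpoint of $e$, we set
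$$f_x(v,e,r)=\begin{cases}(v,e_v^+,\,r-x_u)&\text{if }r>x_u,\\ (u,e_u^+,\,x_u-r)&\text{if }r<x_u.\end{cases}$$
If $r=x_u$, the map is undefined, and the point is called the *singular point* of $e$. Each edge has at most one singular point.

The interval indexed by $(v,e_v^+)$ receives the offsets below $x_v-x_u$ from $v$, and those above it from $u$. Hence $f_x$ is bijective outside finite sets. Lay the intervals side by side, reversing those on one side of the bipartition. Then $f_x$ is a piecewise translation, and it extends to an interval exchange.

To *fire* a vertex $v$ is to subtract from $x_v$ the weights of its neighbours, counted with multiplicity. This is allowed when the result is positive.

**Remark.** This is the combinatorial form of Penner's construction [Pen88]. Vertices are curves, edges are crossings, and a firing undoes a Dehn twist. The same subtractive rule on a triangle is that of [AR91].

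**Lemma 2.2.** *Suppose that $x'$ is obtained from $x$ by a firing, and let $p\in\Omega(x')\subset\Omega(x)$. If $p$ is not singular for $x'$, then $f_{x'}(p)=f_x^n(p)$ for some $n\geq1$. If $p$ is the singular point of $e$ for $x'$, then its $f_x$-orbit reaches the singular point of $e$ for $x$.*

**Proof.** Let $v$ be the fired vertex. The two formulas agree unless $p=(u,e,r)$ with $e$ joining $u$ to $v$. In that case $r<x_u<x_v$, so $f_x(p)=(v,e_v^+,x_v-r)$. The orbit then passes all the other edges at $v$ and arrives at $(v,e,x'_v+x_u-r)$. This point is singular if $r=x'_v$. Its image is $(v,e_v^+,x'_v-r)$ if $r<x'_v$, and $(u,e_u^+,r-x'_v)$ if $r>x'_v$. □

The next lemma is immediate from the definition.

**Lemma 2.3.** *Let $e_1,\dots,e_j$ be consecutive edges at $v$, the last of which leads to $u$. Let $D$ be the sum of the weights of their other endpoints, and let $(v,e_1,r)\in\Omega(x)$. If $0<D-r<x_u$, the orbit of this point reaches $(u,(e_j)_u^+,D-r)$. If $D=r$, it reaches the singular point of $e_j$.* □

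### 2.3. Queue machines.

A *queue machine* has a finite set of states, an alphabet $\{1,\dots,\ell\}$, and a rule $(q,a)\mapsto(q',b,c)$ for each state $q$ and letter $a$, where $b,c\in\{0,\dots,\ell\}$. In state $q$, it removes the first letter $a$ of its queue, appends $b$ and then $c$, and passes to state $q'$. Zeros are not appended. The machine *halts* when its queue is empty. The following fact is standard.

**Lemma 2.4.** *There are a queue machine, a state $q_*$ and a computable sequence of nonempty initial configurations for which halting is undecidable and can only occur in state $q_*$.*

**Proof.** Take a universal Turing machine with a one-sided tape. Write a configuration as a cyclic word ending with blanks and a marker, with the state attached to the scanned letter. Each letter of the next configuration depends only on three consecutive letters.

The queue machine remembers the last two letters it has read. On reading a third, it appends the update of the middle one, preceded by a new blank if that letter is the marker. On reading the halting state, it passes to $q_*$, in which it erases everything. □

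We fix such a machine for the rest of the article.

## 3. A formal game with growing waits.

### 3.1. Ticks and reloads.

Let $R=\mathbb Z[X,X^{-1}]$, and put
$$\lambda=X^4,\qquad \Lambda=X^8,\qquad \tau=X^{-2},\qquad k=1-\Lambda^{-4}.$$
The game has ten *sites*, denoted $M,A,B,H,h_3,h_5,\dots,h_{13}$. Each site $i$ carries a value $z_i$, which is a linear form with coefficients in $R$. A *move* changes one value. We use the following schedule, which has no step 1.

| step | 0 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| site | $H$ | $A$ | $h_3$ | $M$ | $h_5$ | $B$ | $h_7$ | $A$ | $h_9$ | $M$ | $h_{11}$ | $B$ | $h_{13}$ |

For $i\neq M$, let $\alpha_i=\Lambda^{-p}$, where $p$ is the first step of $i$. The *rest position* $[T,s]$ is given by
$$z_M=T-ks,\qquad z_i=\alpha_i s\quad(i\ne M).$$
A *tick* is the move of $M$ from $[T,s]$ to $[T/\Lambda,s]$. A *reload* follows the schedule and goes
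$$\text{from }\ [\,t-\Lambda^{-1}\varepsilon,\ t\,]\quad\text{to}\quad[\,\Lambda^{-30}t-\Lambda^{-34}\varepsilon,\ \varepsilon\,].$$

To complete the definition of a reload, we must give the values of $A$, $B$ and $M$ between their two moves. Solving for the coefficients one at a time, choose $\xi\in\Lambda\mathbb Z[\Lambda]$, of degree at most $25$ in $\Lambda$, such that
$$(1+\Lambda)(\xi-\xi^2)-\Lambda\equiv\Lambda^{25}\pmod{\Lambda^{26}}.\tag{1}$$
Put
$$T_0=1-\Lambda^{-1},\qquad T_1=\Lambda^{-30}-\Lambda^{-34},\qquad \theta_A=\tau,\qquad\theta_B=-\tau/\Lambda,$$
$$\varphi_1=T_0-\tau-(1-\xi)T_1,\qquad \varphi_2=\tau-\xi T_1.$$
The intermediate values are
$$\begin{aligned}z_A&=\Lambda^{-8}(t-\varepsilon)+(\alpha_A-\theta_A)\varepsilon,\\ z_B&=\Lambda^{-12}(t-\varepsilon)+(\alpha_B-\theta_B)\varepsilon,\\ z_M&=\Lambda^{-10}(t-\varepsilon)+(T_0-k-\varphi_1)\varepsilon.\end{aligned}$$

Write $z=z^tt+z^\varepsilon\varepsilon$ and $\bar z=z^t+z^\varepsilon$. We will use the following observations about a reload.

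- The site that moves at step $p$ has $z^t=\Lambda^{-p}$ just before this step. After its last move it has $z^t=0$, except that $z_M^t=\Lambda^{-30}$.
- For a site that moves once, $\bar z_i=\alpha_i$ throughout.
- For $i=A,B$, the quantity $\bar z_i$ decreases by $\theta_i$ and then returns to $\alpha_i$.
- The quantity $\bar z_M$ goes from $T_0-k$ to $T_1-k$, decreasing by $\varphi_1$ and then by $\varphi_2$.

For $n\geq1$, let
$$S(n,s)=[\,(\Lambda^n-\Lambda^{-34})s,\ s\,].$$
Put $t=s$ and $\varepsilon=\Lambda^{-n-33}s$. Then $n$ ticks take $S(n,s)$ to the starting position of a reload, and this reload ends at $S(n+3,\varepsilon)$. We call these $n$ ticks and the reload a *round*. Starting from $S(1,1)$, we obtain an infinite sequence of rounds.

All values in this sequence are positive when $X$ is a large enough real number. Indeed, in a reload each value either equals $\alpha_i\varepsilon$ or has $z^t\ge\Lambda^{-30}$ and $z^\varepsilon=O(1)$, while $\varepsilon\le\Lambda^{-34}t$. During the ticks, $z_M$ decreases to its value at the start of the reload.

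### 3.2. The equations of the moves.

**Lemma 3.1.** *For each site $i$, there are $r_{ij}\in R$ such that every move $z_i\mapsto z_i'$ of $i$ satisfies $z_i-\Lambda z_i'=\sum_{j\neq i}r_{ij}z_j$.*

**Proof.** At step 0, the forms $z_A$ and $z_M$ are a basis of $Rt+R\varepsilon$. At the step of $h_p$, so are $z_H$ and $z_M$. This proves the claim for the sites that move once.

For $i=A,B$, record the values of another site at the two steps of $i$ as a vector $(z^t,\bar z;z^t,\bar z)\in R^4$. Up to units, $H$ and the two sites that immediately follow $i$ give
$$(0,1;0,1),\qquad(1,1;0,1),\qquad(1,1;1,1).$$
The other of the two sites $A,B$ gives a vector whose second and fourth entries differ by a unit. These four vectors span $R^4$.

For $i=M$, a tick has $z_M-\Lambda z'_M=(\Lambda-1)ks$. We therefore add a fifth entry, the coefficient of $s$ during a tick. The sites $H,h_5,h_{11}$ span the vectors whose second, fourth and fifth entries are equal. Subtracting the fifth entry from the second and fourth gives $(-\theta_A,0)$ for $A$ and $(0,-\theta_B)$ for $B$. So the five vectors span $R^5$. □

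To obtain a graph, we need equations with symmetric and positive coefficients.

**Proposition 3.2.** *There are $m_i$, $n_i$ and $w_{ij}=w_{ji}$ ($i\ne j$) in $\mathbb Q(X)$, with $m_M=\Lambda$ and $n_M=1$, having the following properties.*

1. *Every move of a site $i$ satisfies*
$$n_iz_i-m_iz_i'=\sum_{j\ne i}w_{ij}z_j.\tag{2}$$
2. *As $X\to+\infty$, we have $m_i\sim\Lambda$, $n_i\sim1$ and $w_{ij}\sim\Lambda$, except that*
$$m_A\sim\Lambda/\tau,\quad m_H\sim1,\quad n_H\sim\Lambda^{-1},\quad n_{h_{13}}\sim\Lambda^{-16},\quad w_{Hh_3}\sim\Lambda\tau.$$
3. *All $m_i$ and $n_i$ are positive for small $X>0$.*

**Proof.** Call $w_{ih_{p+1}}$ *distinguished* when $i\in\{M,A,B\}$ moves at step $p$. There are six such coefficients. We take as free parameters:

- $n_A$, $m_B$, $n_B$ and the $m_{h_p}$;
- the undistinguished coefficients $w_{ih_p}$ with $i\neq H$.

*Solving the equations.* We show that (2) determines the remaining unknowns as affine functions of the free parameters. At the same time, we show that property 2 holds as soon as it holds for the free parameters.

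The equation of a tick is
$$\sum_{j\ne M}w_{Mj}\alpha_j=(\Lambda-1)k.\tag{3}$$
Given (3), the equations of $M$ at $t=\varepsilon=1$ are
$$w_{MA}\theta_A=(\Lambda-1)T_0-\Lambda\varphi_1,\qquad w_{MB}\theta_B=(\Lambda-1)T_1-\varphi_2.$$
For $A$ and for $B$, the difference of the two equations at $t=\varepsilon=1$ is
$$(m_A+n_A)\theta_A=w_{MA}\varphi_1+w_{AB}\theta_B,\qquad (m_B+n_B)\theta_B=w_{MB}\varphi_2-w_{AB}\theta_A.$$
These four equations determine $w_{MA},w_{MB},w_{AB}\sim\Lambda$ and $m_A\sim\Lambda/\tau$. They also give
$$(m_A+n_A)\theta_A^2+(m_B+n_B)\theta_B^2=(\Lambda-1)(T_0\varphi_1+T_1\varphi_2)-\Lambda\varphi_1^2-\varphi_2^2.\tag{4}$$

Next take the coefficient of $t$ in (2) at the steps $p=12,10,\dots,2$, in this order. The left side is asymptotic to $\Lambda^{-p}$. The right side is $w_{ih_{p+1}}\Lambda^{-p-1}$ plus known terms of size $O(\Lambda^{-p-1})$. This determines the distinguished coefficients, and they are asymptotic to $\Lambda$.

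The coefficient of $t$ at an odd step $p$ now determines $n_{h_p}$. It is asymptotic to $1$ for $p\leq 11$, and
$$n_{h_{13}}=\Lambda^{-17}w_{Mh_{13}}.$$

Equation (3) determines $w_{MH}\sim\Lambda$. For $i\neq M,H$, the coefficient of $\varepsilon$ at the first step of $i$ gives
$$w_{iH}=-m_i(z_i')^\varepsilon-\sum_{j\ne i,H}w_{ij}z_j^\varepsilon.$$
At steps 2 and 3 we have $z_M^\varepsilon=-\Lambda^{-1}$, and just after step 2 we have $z_A^\varepsilon\sim-\tau$. Hence $w_{AH}\sim\Lambda$ and $w_{h_3H}\sim\Lambda\tau$. From step 5 on, $z_M^\varepsilon\to-1$ and $z_j^\varepsilon\to0$ for $j\ne M,H$. Hence the other $w_{iH}$ are asymptotic to $\Lambda$.

Finally, step 0 gives
$$n_H=\sum_{j\ne H}w_{Hj}z_j^t\sim\Lambda^{-1},\qquad m_H=w_{MH}/\Lambda\sim1.$$
All the equations (2) now hold.

*Signs near zero.* We make a second choice of free parameters, ignoring property 2. Let $\omega$ be a very high power of $X$. Set $n_A,m_B,n_B$, the $m_{h_p}$ and $w_{Mh_{13}}$ equal to $\omega$. Choose $w_{Mh_3}$ so that $w_{MH}=\omega$. For $p\le11$, choose $w_{h_ph_{13}}$ so that $n_{h_p}=\omega$. The other free parameters are taken to be zero. Only the signs of $m_A$ and $n_H$ remain to be checked. The estimates below are for $X\to0^+$.

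The right side of (4) is
$$T_1^2\big((1+\Lambda)(\xi-\xi^2)-\Lambda\big)+O(\Lambda^{-35}),$$
which is asymptotic to $\Lambda^{-43}$ by (1). Thus $m_A>0$ and $m_A=O(\Lambda^{-43})$.

Put $w_{ii}=m_i-n_i$, and regard $w$ as a symmetric matrix. With $\Delta=z_i-z_i'$, equation (2) is equivalent to each of
$$(wz)_i=m_i\Delta,\qquad (wz')_i=n_i\Delta.\tag{5}$$
Therefore a move of $i$ decreases $E=\sum_{j,j'}w_{jj'}z_j^tz_{j'}^\varepsilon$ by $(m_i+n_i)\Delta^t\Delta^\varepsilon$. By (3), $E$ equals $(1-\Lambda)\Lambda^{-1}$ at the start of a reload and $(1-\Lambda)\Lambda^{-64}$ at its end. A site that moves once has $\Delta^t\Delta^\varepsilon=-\alpha_i^2$. Hence
$$\sum_{i\ne M,A,B}(m_i+n_i)\alpha_i^2=(1-\Lambda)(\Lambda^{-64}-\Lambda^{-1})+\sum_{\text{moves of }M,A,B}(m_i+n_i)\Delta^t\Delta^\varepsilon.$$
The two moves of $M$ contribute $O(\Lambda^{-44})$ and $O(\Lambda^{-63})$, the latter because $\xi=O(\Lambda)$. Those of $A$ contribute $O(\Lambda^{-59})$. Those of $B$, and all terms on the left other than $n_H$, are negligible by the choice of $\omega$. So $n_H\sim\Lambda^{-64}$, and property 3 holds.

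*Combining the two choices.* Let $F_\infty$ be a value of a free parameter satisfying property 2, and let $F_0$ be its value in the second choice. Replace it by
$$\frac{X^rF_\infty+F_0}{X^r+1}.$$
For large $r$, this has the asymptotics of $F_\infty$ at infinity and agrees with $F_0$ to high order at zero. Since the other unknowns depend affinely on the parameters, all three properties hold. □

## 4. Realization on a finite graph.

### 4.1. Classes and types.

We replace each site $i$ by two *classes* $i^+$ and $i^-$, with values $z_i$ and $z_i/\lambda$. A move of $i$ becomes a move of $i^+$ followed by a move of $i^-$. Put
$$\nu_{i^+}=m_i/\lambda,\qquad \nu_{i^-}=\lambda n_i,\qquad W_{i^+j^-}=W_{j^-i^+}=w_{ij},$$
where $w_{ii}=m_i-n_i$. By (5), every move $y_\iota\mapsto y'_\iota$ of a class $\iota$ satisfies
$$y_\iota-y'_\iota=\sum_\kappa\frac{W_{\iota\kappa}}{\nu_\iota}\,y_\kappa.\tag{6}$$
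Here and below, $\kappa$ ranges over the classes whose sign is opposite to that of $\iota$.

The degree of $\nu_\iota$ in $X$ is an even integer $2g_\iota$. Multiply $y_\iota$ by $X^{g_\iota-2}$, $\nu_\iota$ by $X^{-2g_\iota}$, and $W_{\iota\kappa}$ by $X^{-g_\iota-g_\kappa}$. This preserves (6). By Proposition 3.2, each $\nu_\iota$ now tends to $1$ at infinity and is positive for small $X>0$. Each $W_{\iota\kappa}$ is asymptotic to a positive power of $X$. In particular,
$$\begin{gathered}y_{M^+}=z_M,\quad y_{M^-}=z_M/\lambda,\quad y_{H^+}=z_H/\lambda,\quad y_{H^-}=z_H/\Lambda,\\ W_{M^-M^+}\sim\lambda,\quad W_{M^-H^+}\sim\Lambda,\quad W_{H^+H^-}\sim\lambda.\end{gathered}\tag{7}$$

We also have
$$z_i-z_i'=(1-\Lambda^{-1})z_i+\Lambda^{-1}(z_i-\Lambda z_i')=(\Lambda-1)z_i'+(z_i-\Lambda z_i').$$
So Lemma 3.1 provides $\rho_{\iota\kappa}\in R$ such that every move of $\iota$ satisfies
$$y_\iota-y_\iota'=\sum_\kappa\rho_{\iota\kappa}y_\kappa.\tag{8}$$

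We now choose the value of $X$. Let $J$ be the nilpotent Jordan block of size $d$, and let $N$ be a large integer. Put
$$U=\mathrm{Id}+NJ,\qquad P=(U^{\mathsf T}U)^{-1}\in \mathrm{SL}_d(\mathbb Z).$$
The matrix $U$ has $d-1$ singular values in $[N-1,N+1]$. Hence the symmetric matrix $P$ has $d-1$ positive eigenvalues $\gamma_2,\dots,\gamma_d\sim N^{-2}$ and one eigenvalue $\gamma=\gamma_1\sim N^{2d-2}$. Let $\mathbf u=\mathbf u_1,\dots,\mathbf u_d$ be a corresponding orthonormal eigenbasis.

From now on, all estimates are for $N\to\infty$, with constants that may depend on $d$. A quantity is *small* if it is $O(N^C)$ for an exponent $C$ **independent of $d$**. For a fixed rational function $F$,
$$F(P)=F(\gamma)\,\mathbf u\mathbf u^{\mathsf T}+\text{small}.\tag{9}$$
Only finitely many exponents $C$ will occur. We fix $d$ so large that all our small quantities are $o(\gamma)$, and then take $N$ large.

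Since $\nu_\iota(\gamma)\to1$ and $\nu_\iota$ is positive for small $X>0$, there is a small power $\sigma\to\infty$ of $N$ such that $\sigma^2\nu_\iota(P)\geq\mathrm{Id}$ for all $\iota$.

**Lemma 4.1.** *For each class $\iota$, there is a probability $\pi_\iota$ on a finite set $\mathcal C_\iota\subset\mathbb Z^d$ such that:*

- *every $\mathbf c\in\mathcal C_\iota$ is small, with $\pi_\iota(\mathbf c)\asymp1$ and $\mathbf c\cdot\mathbf u\sim\sigma$;*
- *the mean of $\mathbf c$ is a multiple of $\mathbf u$, and the mean of $\mathbf c\mathbf c^{\mathsf T}$ is $\sigma^2\nu_\iota(P)$;*
- *each standard basis vector is a difference of two elements of $\mathcal C_\iota$.*

**Proof.** Let $b_j=(\sigma^2\nu_\iota(\gamma_j)-\frac12)^{1/2}$. Choose uniformly one of the vectors
$$b_1\mathbf u\pm\sqrt{d-1}\,b_j\mathbf u_j,\qquad 2\le j\le d.$$
Then round its coordinates independently, as follows. A coordinate $n+\delta$, with $n\in\mathbb Z$ and $|\delta|\le\frac12$, becomes $n\pm1$ with probability $\frac12(\delta^2+\frac12\pm\delta)$, and becomes $n$ otherwise. These three probabilities are at least $\frac18$. The rounding error has mean zero and variance $\frac12$. The claims follow. □

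A *type* is a pair $(\iota,\mathbf c)$ with $\mathbf c\in\mathcal C_\iota$. Its *factor* is the positive number $\mathbf c\cdot\mathbf u$.

**Lemma 4.2.** *Let $(D_{\mathbf c})_{\mathbf c\in\mathcal C_\iota}$ be real numbers, and let $\mathbf a\in\mathbb Z^d$ be such that $\mathbf a-\sum D_{\mathbf c}\mathbf c$ is small. There are integers $\widehat D_{\mathbf c}$ such that $\sum\widehat D_{\mathbf c}\mathbf c=\mathbf a$ and $\widehat D-D$ is small. If $\mathbf a$ is random, with finitely many values and mean $\sum D_{\mathbf c}\mathbf c$, then $\widehat D$ can be chosen random, with finitely many values and mean $D$.*

**Proof.** Round each $D_{\mathbf c}$ randomly to an adjacent integer, preserving its mean. Correct the small error in the sum by writing each basis vector as a fixed difference of two elements of $\mathcal C_\iota$. The correction is linear in the error, so it has mean zero whenever the error does. □

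**Lemma 4.3.** *Let $\zeta=\sum_j F_j(\gamma)\mu_j$, where the $\mu_j$ are factors and the $F_j$ form a fixed finite list in $R$. Suppose that $\zeta/\sigma\geq\gamma$. Then, for any class $\iota$, the number $\zeta$ is a sum of $O(\zeta/\sigma)$ factors of types of class $\iota$.*

**Proof.** Write $\mu_j=\mathbf c_j\cdot\mathbf u$, and let $\mathbf a=\sum F_j(P)\mathbf c_j\in\mathbb Z^d$. Then $\mathbf a\cdot\mathbf u=\zeta$, and $\mathbf a-\zeta\mathbf u$ is small by (9). By Lemma 4.1, we can write $\zeta\mathbf u=\sum D_{\mathbf c}\mathbf c$ with $D$ proportional to $\pi_\iota$, so that $D_{\mathbf c}\asymp\zeta/\sigma$. The integers given by Lemma 4.2 are then positive. □

### 4.2. The graph.

A *star* is a vertex with a type, together with half-edges labelled by types of the opposite sign. A *gluing* of a collection of stars pairs their half-edges so that each half-edge leads to a vertex of the type on its label. The result is a bipartite graph. We write $\mu(v)$ for the factor of a vertex $v$.

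**Proposition 4.4.** *There is a finite collection of stars, containing every type, with the following properties.*

1. *For any two types, the stars of each type have the same total number of half-edges labelled by the other.*
2. *A star of class $\iota$ has $\asymp W_{\iota\kappa}(\gamma)$ half-edges labelled by each type of class $\kappa$.*
3. *In any gluing, give a vertex $v$ of class $\iota$ the weight $\mu(v)y_\iota$, evaluated at $X=\gamma$. Then each move of $\iota$ is realized by firing every vertex of that class once.*

**Proof.** Fix a type $(\iota,\mathbf c)$, and set
$$D(\kappa,\mathbf c')=\pi_\kappa(\mathbf c')\,\sigma^{-2}\,\mathbf c^{\mathsf T}\Big(\frac{W_{\iota\kappa}}{\nu_\iota\nu_\kappa}\Big)(P)\,\mathbf c'.$$
By (9), this number is $\asymp W_{\iota\kappa}(\gamma)$. By Lemma 4.1,
$$\sum_{\mathbf c'}D(\kappa,\mathbf c')\,\mathbf c'=(W_{\iota\kappa}/\nu_\iota)(P)\,\mathbf c.\tag{10}$$

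Consider the space of families $(F_\kappa)$ in $\mathbb Q(X)$ such that $\sum F_\kappa y_\kappa=0$ at every move of $\iota$. Choose a basis $F^1,\dots,F^h$ whose entries belong to $R$ and have nonpositive degree. The integer matrices $F^j_\kappa(P)$ are then small. By (6) and (8), the right side of (10) equals
$$\rho_{\iota\kappa}(P)\mathbf c+\sum_jF^j_\kappa(P)\,\mathbf b_j$$
for some $\mathbf b_j\in\mathbb Q^d$ independent of $\kappa$.

Round the coordinates of the $\mathbf b_j$ randomly to adjacent integers, preserving their means. This produces integer vectors $\mathbf a_\kappa$ with mean (10), at a small distance from that mean. At every move of $\iota$, they satisfy
$$\sum_\kappa(\mathbf a_\kappa\cdot\mathbf u)\,y_\kappa=(\mathbf c\cdot\mathbf u)(y_\iota-y_\iota')\qquad\text{at }X=\gamma.$$
Lemma 4.2 gives random integers $\widehat D(\kappa,\mathbf c')$ with mean $D(\kappa,\mathbf c')$ and $\sum_{\mathbf c'}\widehat D(\kappa,\mathbf c')\mathbf c'=\mathbf a_\kappa$. They are positive because $\widehat D-D$ is small. They describe a random star, each outcome of which satisfies properties 2 and 3.

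Give this random star total mass $\pi_\iota(\mathbf c)$. The expression $\pi_\iota(\mathbf c)D(\kappa,\mathbf c')$ is symmetric in the two types. So property 1 holds for finitely many stars with positive real multiplicities. It is a homogeneous linear system with integer coefficients, and therefore also has a solution in positive integers. □

We may take any number of copies of this collection. By property 1, every partial gluing extends to a gluing. The cyclic orders are still entirely free.

## 5. Simulation of a queue machine.

All elements of $R$ are now evaluated at $\gamma$, so that $\lambda=\gamma^4$ and $\Lambda=\gamma^8$. Fix a factor $\mu_*$ and put $\beta=\mu_*/\gamma$. A letter $a$ will be represented by the digit $a\beta$.

### 5.1. Choice of the cyclic orders.

For each state $q$ and letter $a$, choose distinct vertices
$$Y_q,\ Z_{q,a}\ \text{ of class }M^-,\qquad Q_q\ \text{ of class }M^+,\qquad V_q\ \text{ of class }H^+.$$
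Join $Y_q$ to $Q_q$ by an edge $e_q$, and by one more edge $g_{q,a}$ for each $a$. Join $V_q$ to $Y_q$ and to each $Z_{q,a}$. For each rule $(q,a)\mapsto(q',b,c)$, join $Z_{q,a}$ to $Q_{q'}$ by an edge $g'_{q,a}$.

At $Q_q$, place the edges of the forms $g_{q,a}$ and $g'_{p,a}$ consecutively, followed by $e_q$. For such an edge $g$, let $\mu_g$ be the sum of the factors of the neighbours along the edges after $g$, up to and including $e_q$. Then $\mu(Y_q)\le\mu_g=O(\sigma)$.

A *run with parameters $(\eta,\eta')$* ending at $g$ is a sequence of consecutive edges at the endpoint of $g$ of class $M^-$. Its last edge must be $g$. Its edges must lead only to the classes $M^+$ and $H^+$, and the sums of the corresponding factors must be, respectively,
$$\eta+\mu_g/\lambda\qquad\text{and}\qquad\lambda(k\eta+\eta').$$

For each rule $(q,a)\mapsto(q',b,c)$, put
$$\begin{aligned}\mu_{q,a}&=\mu(Y_q)+\sum_{a'<a}\mu(Z_{q,a'}),\\ \zeta_{q,a}&=\lambda\big(a\beta-\Lambda^{-4}\mu_{q,a}-(\Lambda^{-29}+c\Lambda^{-30}+b\Lambda^{-32})\beta\big),\\ \eta_{q,a}&=\beta\lambda\Lambda^{-34}+\mu_{q,a}/(\lambda\Lambda)-\mu(V_q)/\lambda.\end{aligned}$$

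**Lemma 5.1.** *The gluing and the cyclic orders can be completed so that the following hold.*

- *At $Y_q$, the edge after $e_q$ leads to $V_q$. For each $a$, the edges after $e_q$, up to and including $g_{q,a}$, form a run with parameters $(a\beta\lambda,0)$.*
- *At $Z_{q,a}$, the edges after the chosen edge to $V_q$, up to and including $g'_{q,a}$, form a run with parameters $(\beta\lambda,\eta_{q,a})$.*
- *At $V_q$, consider the edges after the chosen edge to $Z_{q,a}$, up to and including the chosen edge to $Y_q$. They lead only to the classes $M^-$ and $H^-$, with sums of factors $\mu_{q,a}$ and $\zeta_{q,a}$.*

**Proof.** At $Y_q$, order the chosen edges as $e_q$, the edge to $V_q$, and then $g_{q,1},\dots,g_{q,\ell}$. At $V_q$, order them as the edges to $Z_{q,\ell},\dots,Z_{q,1},Y_q$. It remains to fill the gaps between chosen edges with half-edges whose labels have prescribed sums of factors.

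These sums have the form required in Lemma 4.3. They are asymptotic to $\sigma\lambda/\gamma$ for the classes $M^+$ and $H^-$, and to $\sigma\Lambda/\gamma$ for $H^+$. So we need $o(\lambda)$ half-edges in the first two cases and $o(\Lambda)$ in the third. By (7) and Proposition 4.4, enough half-edges of each label are available. Place all unused half-edges outside the specified portions of the cyclic orders, and complete the gluing arbitrarily. □

We fix this ribbon graph. Let $f$ be its interval exchange for the weights of the position $S(1,1)$. Write $\langle q,r\rangle$ for the point $(Y_q,(e_q)^+_{Y_q},r)$.

We will follow a point through the successive firings. At any time we may apply the map of the current weights, since by Lemma 2.2 this moves the point forward along its $f$-orbit. We need only check that the point belongs to the smaller domain after each firing.

A *reading time* is the moment between the moves of $M^+$ and $M^-$, either in a tick or at step 10 of a reload. Let $[T,s]$ be the rest position at the end of that tick or reload.

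**Lemma 5.2.** *At a reading time, consider a point at the first edge of a run with parameters $(\eta,\eta')$ leading to $Q_q$. Suppose that its offset is $\eta T+\eta's+r$, where*
$$0\le r<\mu(Y_q)(T-ks)/\lambda.$$
*If $r>0$, its orbit reaches $\langle q,r\rangle$ after the move of $M^-$. If $r=0$, its orbit reaches the singular point of $e_q$.*

**Proof.** Put $x=T-ks$, and let $g$ be the last edge of the run. By (7), the weights along the run have sum
$$(\eta+\mu_g/\lambda)x+(k\eta+\eta')s=\eta T+\eta's+\mu_gx/\lambda.$$
We have $0<\mu_gx/\lambda-r<\mu(Q_q)x$. By Lemma 2.3, the point enters $Q_q$ with offset $\mu_gx/\lambda-r$.

Now fire the class $M^-$. The weights along the edges after $g$, up to and including $e_q$, then have sum $\mu_gx/\lambda$. A second application of Lemma 2.3 concludes. □

### 5.2. One round.

A *padded word* is a sequence $\mathsf a=(a_0,\dots,a_n)$ in $\{0,\dots,\ell\}$ with no two adjacent nonzero terms. It represents the queue obtained by deleting the zeros, with the front at index $0$. At the position $S(n,s)$, we encode it by the offset
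$$r(\mathsf a,s)=\frac\beta\lambda\sum_{j=0}^na_j\Lambda^js.$$
Since $\beta=o(\sigma)$, this offset is less than the weight of $Y_q$. The estimates below are uniform in $n$ and $\mathsf a$.

**Proposition 5.3.** *Let $\mathsf a$ be a nonzero padded word, and let $q$ be a state. Let $(q',b,c)$ be given by the rule for $(q,a_0)$ if $a_0\ne0$, and be $(q,0,0)$ otherwise. Put*
$$\mathsf a'=(a_1,\dots,a_n,0,b,0,c).$$
*During the round from $S(n,s)$ to $S(n+3,\varepsilon)$, the orbit of $\langle q,r(\mathsf a,s)\rangle$ reaches $\langle q',r(\mathsf a',\varepsilon)\rangle$ if $\mathsf a'\ne0$. If $\mathsf a'=0$, it reaches the singular point of $e_{q'}$.*

**Proof.** Recall that $t=s$ and $\varepsilon=\Lambda^{-n-33}t$. Number the ticks $j=n,\dots,1$. Tick $j$ ends at $[T,t]$, where $T=\Lambda^{j-1}t-\Lambda^{j-2}\varepsilon$. Put
$$r_j=\frac\beta\lambda\Big(\sum_{i\le j}a_i\Lambda^it+\sum_{i>j}a_i\Lambda^{i-1}\varepsilon\Big)>0.$$
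The second sum is $O(\Lambda^{-34}t)$. Also $r_n=r(\mathsf a,s)$ and
$$r_j=a_j\beta\lambda T+r_{j-1}.$$

*The ticks.* Suppose that the point is $\langle q,r_j\rangle$ before tick $j$. If $j\ge2$, or if $j=1$ and $a_0=0$, then
$$r_{j-1}=o\big(\sigma(T-kt)/\lambda\big).$$
If $a_j=0$, we leave the point in place, and it belongs to the new domain. If $a_j\neq0$, we apply Lemma 5.2 to the run ending at $g_{q,a_j}$. In both cases the point is $\langle q,r_{j-1}\rangle$ after the tick.

*The reload when $a_0=0$.* Here $r_0=r(\mathsf a',\varepsilon)=O(\beta\Lambda^{-34}t/\lambda)$. This is less than the weight of $Y_q$ throughout the reload, so we leave the point in place.

*The reload when $a_0=a\ne0$.* Here $a_1=0$, so the offset before the last tick is $r_1=r_0\sim a\beta t/\lambda$. This is less than the weight $\mu(V_q)t/\lambda$ of $V_q$. We let the point enter $V_q$, with offset $\mu(V_q)t/\lambda-r_0$, and then perform the last tick.

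The vertex $V_q$ is now about to fire, so the weights of its neighbours have sum $\mu(V_q)(t-\varepsilon)/\lambda$. By Lemma 5.1, the edges from the position of the point up to and including the chosen edge to $Z_{q,a}$ contribute
$$D=\mu(V_q)\frac{t-\varepsilon}\lambda-\mu_{q,a}\frac{\Lambda^{-4}t-\Lambda^{-1}\varepsilon}\lambda-\zeta_{q,a}\frac t\Lambda.$$
Put $T'=\Lambda^{-30}t-\Lambda^{-34}\varepsilon$ and
$$r'=r(\mathsf a',\varepsilon)=r_0+\frac\beta\lambda\big(b\Lambda^{-32}+c\Lambda^{-30}-a\big)t.$$
The definitions of $\zeta_{q,a}$ and $\eta_{q,a}$ give
$$D-\big(\mu(V_q)t/\lambda-r_0\big)=\beta\lambda T'+\eta_{q,a}\varepsilon+r'.$$
This number is asymptotic to $\beta\lambda\Lambda^{-30}t$. It is therefore positive, and it is less than the weight of $Z_{q,a}$ until the reading time of step 10, since that weight is at least of order $\sigma\Lambda^{-10}t/\lambda$.

By Lemma 2.3, the point enters $Z_{q,a}$ with this offset. We leave it there until step 10. Since $0\le r'=O(\beta\Lambda^{-30}t/\lambda)$, Lemma 5.2 applies to the run ending at $g'_{q,a}$. Finally, $r'=0$ exactly when $\mathsf a'=0$, and the remaining steps do not change the weight of $Y_{q'}$. □

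## 6. Undecidability theorem.

**Proof of Theorem 1.1.** Let $K$ be the number field generated by $\gamma$ and the coordinates of $\mathbf u$. The exchange $f$ of Section 5 is defined over $K$.

*Assertion 1.* Take an initial configuration from Lemma 2.4, with state $q$. Write its queue as a padded word $(a_0,\dots,a_n)$ with $n\equiv1\pmod3$. The game reaches a position $S(n,s)$ with $s$ computable. Let $x\in I\cap K$ be the point $\langle q,r(\mathsf a,s)\rangle$.

Each round moves every letter one place towards the front. By Proposition 5.3, the orbit of $x$ therefore follows the whole computation. If the machine halts, Lemma 2.2 shows that this orbit reaches the singular point $z$ of $e_{q_*}$ for the initial weights. If the machine does not halt, the point moves infinitely often, and its entire forward orbit avoids the singular points. Thus $f^n(x)=z$ for some $n\ge0$ if and only if the machine halts.

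*Assertion 2.* Suppose that minimality can be decided. We show that the problem in assertion 1 can then be decided. Since $f$ is fixed, its decomposition from Theorem 2.1 is finite data that can be built into the algorithm. The problem is immediate unless $x$ and $z$ lie in the same minimal component. Place the intervals of this component side by side, to obtain a fixed minimal exchange $g$. Let $\Sigma$ consist of its breakpoints and $z$.

Let $\mathcal F$ be the finite set of functions with values in $\mathbb Z/2$ that are constant on the half-open intervals cut out by $\Sigma$. For $\psi\in\mathcal F$, put $\phi=\mathbf 1_{[0,x)}+\psi$ and
$$g_\psi(y,j)=(g(y),\,j+\phi(y)),\qquad j\in\mathbb Z/2.$$
This is an exchange of at most $n_0=2\operatorname{Card}\Sigma+2$ intervals, defined over $K$. We claim that $x$ belongs to the two-sided orbit of $\Sigma$ if and only if some $g_\psi$ is not minimal.

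For every $y$, the function $\mathbf 1_{[0,g(y))}\circ g+\mathbf 1_{[0,y)}$ belongs to $\mathcal F$. If $x$ lies in the orbit of $\Sigma$, it follows by induction that
$$\mathbf 1_{[0,x)}+\psi=\chi+\chi\circ g\tag{11}$$
for some $\psi\in\mathcal F$ and some step function $\chi$. The graph of $\chi$ is then invariant under $g_\psi$, which is not minimal.

Conversely, suppose that $g_\psi$ is not minimal. It has infinite order, so by Theorem 2.1 it preserves a proper nonempty finite union of half-open intervals. The number of points of this set above $y$ is a $g$-invariant step function. It is therefore constant, and equal to $1$. So the set is the graph of a step function $\chi$ satisfying (11).

If the orbit of $x$ avoided $\Sigma$, then $g$ would be a translation near each point of this orbit. The right side of (11) would have an even number of jumps on the orbit, while the left side has exactly one. This proves the claim.

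We can thus decide whether $x$ lies in the orbit of $\Sigma$. If it does not, it never reaches $z$. If it does, a search finds $n\in\mathbb Z$ and $y\in\Sigma$ with $x=g^n(y)$. For each $y\in\Sigma$, there is at most one $m\in\mathbb Z$ with $g^m(y)=z$, and this is again finite data. The point $x$ reaches $z$ exactly when this $m$ exists and $m\ge n$. This contradicts assertion 1. □

**Corollary 6.1.** *No algorithm decides, for a compact translation surface glued from a polygon with algebraic vertices, whether every infinite vertical half-leaf is dense.*

**Proof.** Glue the top of $I\times[0,1]$ to its bottom by a given interval exchange, and glue the vertical sides together. By Theorem 2.1, the stated property holds exactly when the exchange is minimal. □

**Remark.** The computation above is carried by one orbit and does not influence the induction. The method therefore does not tell whether one can decide that an algebraic interval exchange has finite order. It also leaves open the case of fields of small degree, starting with cubic fields.

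## References

[AR91] P. Arnoux and G. Rauzy, *Représentation géométrique de suites de complexité $2n+1$*, Bull. Soc. Math. France 119 (1991).

[Bos88] M. Boshernitzan, *Rank two interval exchange transformations*, Ergodic Theory Dynam. Systems 8 (1988).

[BC97] M. Boshernitzan and C. R. Carroll, *An extension of Lagrange's theorem to interval exchange transformations over quadratic fields*, J. Anal. Math. 72 (1997).

[DS17] I. Dynnikov and A. Skripchenko, *Minimality of interval exchange transformations with restrictions*, J. Mod. Dyn. 11 (2017).

[GKO23] F. Ghahremani, E. Kelmendi and J. Ouaknine, *Reachability in injective piecewise affine maps*, Proceedings of LICS 2023.

[Kea75] M. Keane, *Interval exchange transformations*, Math. Z. 141 (1975).

[KCG94] P. Koiran, M. Cosnard and M. Garzon, *Computability with low-dimensional dynamical systems*, Theoret. Comput. Sci. 132 (1994).

[KPS08] O. Kurganskyy, I. Potapov and F. Sancho-Caparrini, *Reachability problems in low-dimensional iterative maps*, Internat. J. Found. Comput. Sci. 19 (2008).

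[Mai43] A. G. Maier, *Trajectories on closed orientable surfaces*, Mat. Sbornik 12(54) (1943).

[Moo90] C. Moore, *Unpredictability and undecidability in dynamical systems*, Phys. Rev. Lett. 64 (1990).

[Pen88] R. C. Penner, *A construction of pseudo-Anosov homeomorphisms*, Trans. Amer. Math. Soc. 310 (1988).
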